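\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ipp}{\textsc{ipp}}
\newcommand{\awp}{\textsc{awp}}
\newcommand{\Ent}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\hel}{\operatorname{hel}}

\title{Increasing Paths of Length $n/\log^{3/2} n$\\ in Edge-Ordered Complete Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An edge-ordered graph is a temporal graph whose edges appear one at a time,
each exactly once. In 1971, Chv\'atal and Koml\'os asked how long an
increasing path is guaranteed in every edge-ordering of $K_n$. We prove that
there is always one of length $\Omega(n/\log^{3/2} n)$, which answers their
question up to a polylogarithmic factor. The best bound in the literature is
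$n/2^{O(\sqrt{\log n\log\log n})}$. For graphs with $n$ vertices and average
degree $d$, we obtain $\Omega(d/\log^{3/2} n)$. The proof has parallels with the halving
and averaging idea that Dogeas, Erlebach, Kammer, Meintrup and Moses used to
explore symmetric temporal graphs, and rests on an entropy
potential.

The bound holds in a more general setting, in which after every step of the
walk an adversary may forbid one more outgoing edge at every vertex. In this
setting we show that the exponent $3/2$ is optimal: on $K_{n,n}$, the
adversary can keep all increasing walks to length
$O(n(\log\log n/\log n)^{3/2})$.
\end{abstract}

\section{Introduction}

A graph of large average degree contains a long path. In a temporal graph,
where edges can be used only at prescribed times, the corresponding statement
is much harder to prove. Consider a traveller in a country where every two
cities are connected on exactly one occasion, in both directions. She wants
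to make as many trips as possible without entering any city twice. Whenever
the next connection leads to a city she has seen, she has to let it go, and it
does not come back. An unfavourable timetable may send almost all of her
upcoming connections to such cities.

In this paper we study two problems of this kind. The \emph{increasing path
problem} (\ipp) is due to Chv\'atal and Koml\'os~\cite{CK}. It asks for the
\emph{altitude} $f(G)$ of a graph $G$, the largest $\ell$ such that every
total order of the edges admits a path of $\ell$ edges that are traversed in
increasing order. The original and central case is $G=K_n$. The
\emph{admissible walk problem} (\awp) is a generalization that we introduce
here. It is motivated by the observation that, in \ipp, a visit to a vertex
$w$ takes away at most one option at every other vertex, namely the edge to
$w$. In \awp, an adversary decides which option is taken away, and the
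decision may depend on the whole walk so far.

Our starting point is the work of Dogeas, Erlebach, Kammer, Meintrup and
Moses~\cite{DEKMM} on a different problem, the exploration of temporal graphs
with many automorphisms. We show that their way of keeping the later part of a
walk away from its earlier part has a counterpart in graphs with no symmetry.

\subsection{Our Contributions}

The problems are defined in Section~\ref{sec:pre}. Section~\ref{sec:util}
develops our main tool, an exchange lemma for two probability distributions on
the leaves of a forest. The remaining sections contain the following results.

\medskip\noindent\textbf{Lower bounds.}
In Section~\ref{sec:lower} we prove that every graph $G$ with $n\ge2$ vertices
and average degree $d$ satisfies
\[
  f(G)=\Omega\!\left(\frac{d}{\log^{3/2}n}\right),
  \qquad\text{and in particular}\qquad
  f(K_n)=\Omega\!\left(\frac{n}{\log^{3/2}n}\right)
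\]
(Corollary~\ref{cor:paths}). This improves the bound
$d/2^{O(\sqrt{\log d\log\log n})}$ of Buci\'c, Kwan, Pokrovskiy, Sudakov, Tran
and Wagner~\cite{BKPSTW}. Since $f(K_n)<n$, it determines $f(K_n)$ up to a
polylogarithmic factor. We deduce it from the same bound for \awp{}
(Theorem~\ref{thm:main}), which also gives increasing paths that are rainbow
in a given proper edge-colouring.

\medskip\noindent\textbf{Upper bound.}
In Section~\ref{sec:upper} we construct an instance of \awp{} on $K_{N,N}$ in
which every admissible walk has length $O(N(\log\log N/\log N)^{3/2})$
(Theorem~\ref{thm:upper}). So the exponent $3/2$ is exactly right for \awp.
This upper bound does not apply to \ipp, and we do not determine the exact
order of $f(K_n)$. It shows that a smaller exponent for \ipp{} would need an
argument that uses more than the loss of one option per visit at each vertex.

\subsection{Technical Overview and Challenges}

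Dogeas et al.~\cite{DEKMM} build a walk from two recursively constructed
halves. They move the second half by an automorphism, chosen among those that
put its start in a set $X$. Under a random automorphism, every position of a
walk is uniformly distributed in its orbit. By averaging, the two halves
therefore overlap little once $X$ is much larger than the first half. The
price is the time needed to reach $X$, which is paid at every level of the
recursion.

Three difficulties arise for \ipp. There are no automorphisms to average
over. A small overlap is not enough, because a path may not repeat any vertex.
Finally, for a good bound the $\Theta(\log n)$ levels have to share their
cost.

In place of the automorphisms we use a fractional population of agents, with
mass exactly one at every vertex at all times. When an edge appears, its
endpoints exchange some of their agents. An agent that is forbidden to cross
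stays where it is, so no overlap is ever created. If too much mass is
forbidden to cross, we reject the edge. The task is to bound the number of
rejected edges.

Each initial segment of a walk forbids only one edge at a vertex $u$. So few
edges at $u$ are rejected if the mix of initial segments present at $u$
changes slowly (Lemma~\ref{lem:reject}). We pay for these changes with
entropy. The counterpart of $\log|X|$ is the entropy of an agent's current
position given an initial segment of its history, and it is $O(\log n)$. We
allow an exchange only if it raises the sum of these entropies by at least
$\gamma$ times the change that it causes. The total change is then
$O(\gamma^{-1}\log n)$ per accepted edge (Lemma~\ref{lem:movement}).

The main challenge is to show that this restriction still lets a constant mass
cross every accepted edge, and here we use a halving argument. We split the histories
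into their first half, the next quarter, and so on. After an optimal exchange,
the two endpoints disagree about each piece, given the earlier pieces, by
$O(\gamma)$ in Hellinger distance, apart from an error caused by the agents
that may not cross. These errors telescope, and the disagreements add up
\emph{in squares}. We can therefore take $\gamma$ of order $1/\sqrt{\log n}$
(Lemma~\ref{lem:exchange}). Adding the disagreements linearly would force
$\gamma=O(1/\log n)$ and give only $n/\log^2n$.

The square root has a geometric counterpart in the upper bound. Increasing
walks in the lexicographically ordered $K_{N,N}$ are monotone staircases. At
most places and scales, a long staircase is straight up to a relative error of
about $1/\sqrt{\log N}$ (Lemma~\ref{lem:straight}). The adversary extrapolates
the walk and forbids random edges near the predicted line.

\subsection{Related Work}

\noindent\textbf{Increasing paths.}
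Graham and Kleitman~\cite{GK} proved $f(K_n)=\Omega(\sqrt n)$, and
R\"odl~\cite{Rodl} proved $f(G)=\Omega(\sqrt d)$. Milans~\cite{Milans}
introduced height tables and obtained $f(K_n)=\Omega((n/\log n)^{2/3})$.
Buci\'c et al.~\cite{BKPSTW} combined height tables with regularization to
reach $n/2^{O(\sqrt{\log n\log\log n})}$. Our proof uses neither tool. From
above, Calderbank, Chung and Sturtevant~\cite{CCS} showed
$f(K_n)\le(1/2+o(1))n$. A random ordering of $K_n$ has an increasing
Hamiltonian path with high probability~\cite{Martinsson}.

The idea of placing an agent at every vertex and swapping agents along the
edges is the \emph{pedestrian argument}, Friedgut's proof of the
Graham--Kleitman theorem on increasing trails (see~\cite{Winkler}). Lavrov and
Loh~\cite{LL} and De Silva et al.~\cite{DMPRT} adapted it to paths by refusing
swaps that would repeat a vertex. Our process is a fractional version of
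theirs, with a new rule for choosing which agents to swap.

\medskip\noindent\textbf{Exploration.}
Dogeas et al.~\cite{DEKMM} explore always-connected temporal graphs with $r$
orbits in $O(rn^{1+\epsilon})$ steps. Kammer, Kiefer and Meintrup~\cite{KKM}
improved this to $O(qn\log^3n)$, where $q\le r$ is a Weisfeiler--Leman
parameter. In these works the walk may repeat vertices.

\medskip\noindent\textbf{Other Related Work.}
Sums of entropies over the levels of a tree were used to control movement
costs in online algorithms by Bubeck, Cohen, Lee, Lee and
M\k{a}dry~\cite{BCLLM}, and our potential has this form. The principle that a
curve of bounded length is nearly straight at most scales, with
square-summable errors, goes back to Jones~\cite{Jones}. We prove the
elementary version that we need.

\section{Preliminaries}\label{sec:pre}

\noindent\textbf{Basic terminology.}
Graphs are finite, simple and undirected, and $[N]=\{1,\dots,N\}$. An
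\emph{edge-ordered graph} has $n\ge2$ vertices and edges $e_1<\dots<e_M$. Its
average degree is $d=2M/n$. We say that $e_t$ appears at time $t$. A walk is
\emph{increasing} if its edges appear at strictly increasing times. Its
\emph{length} is its number of edges. Every sequence counts as a prefix of
itself.

\medskip\noindent\textbf{Admissible Walk Problem.}
A \emph{blocking rule} $\B$ assigns to every increasing walk $Q$ a set $\B(Q)$
of ordered pairs $(u,v)$ of adjacent vertices. For an integer $s\ge1$, the
rule is \emph{$s$-bounded} if for every $Q$ and every $u$ there are at most
$s$ vertices $v$ with $(u,v)\in\B(Q)$. An increasing walk $v_0v_1\dots v_k$ is
\emph{admissible} if
\[
  (v_j,v_{j+1})\notin\B(v_0\dots v_i)\qquad\text{for all }0\le i\le j<k .
\]
Prefixes of admissible walks are admissible. The problem \awp{} asks for the
length of a longest admissible walk.

\medskip\noindent\textbf{Increasing Path Problem.}
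Let $\B(Q)$ consist of all pairs $(u,w)$ such that $w$ is the last vertex of
$Q$ and $u$ is adjacent to $w$. This rule is $1$-bounded, and its admissible
walks are exactly the increasing paths. We call it the \emph{path rule}.

\medskip\noindent\textbf{Distances between distributions.}
For probability vectors $p,q$ on a finite set, let
\[
  D(p\|q)=\sum_ip_i\ln\frac{p_i}{q_i},\qquad
  \hel(p,q)=\sum_i\bigl(\sqrt{p_i}-\sqrt{q_i}\bigr)^2
\]
be the relative entropy and the squared Hellinger distance. Here and below, a
logarithmic term with coefficient zero is zero. The following facts are
standard.

\begin{lemma}\label{lem:facts}
Let $p,q,w$ be probability vectors on the same finite set.
\begin{enumerate}
\item[(a)] $\hel(p,q)\le2D(p\|w)+2D(q\|w)$.
\item[(b)] $\sum_i|p_i-q_i|\le2\sqrt{\hel(p,q)}$.
\item[(c)] Merging coordinates does not increase $\hel(p,q)$.
\item[(d)] For positive numbers $a_i,b_i$ with sums $a,b$, we have
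$\sum_i\frac{a_i}{a}\ln\frac{a_i}{b_i}\ge\ln\frac ab$.
\end{enumerate}
\end{lemma}

\begin{proof}
From $\ln z\le2(\sqrt z-1)$ we get
$D(p\|w)\ge2-2\sum_i\sqrt{p_iw_i}=\hel(p,w)\ge0$. Together with
$\hel(p,q)\le2\hel(p,w)+2\hel(q,w)$, this gives (a). Parts (b) and (c) follow
from the Cauchy--Schwarz inequality. Part (d) is the statement $D\ge0$ for the
vectors $(a_i/a)$ and $(b_i/b)$.
\end{proof}

\section{Entropy Utilities}\label{sec:util}

This section analyses a single exchange and makes no reference to graphs. In
the application, the leaves of the forest below are the histories of the
agents, and the inner nodes are their prefixes.

A finite rooted forest is \emph{levelled} if in each of its trees all leaves
have the same distance from the root. Different trees may have different
depths. The \emph{height} $h(x)$ of a node $x$ is its distance to the leaves
below it. For a measure $\mu$ on the leaves, $\mu(x)$ denotes the total mass
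of the leaves in the subtree of $x$. Define
\[
  \Ent(\mu)=\sum_x\mu(x)\ln\frac1{\mu(x)},\qquad
  \|\mu-\nu\|=\sum_x|\mu(x)-\nu(x)|,
\]
where both sums run over \emph{all} nodes.

For the rest of the section, fix an integer $J\ge1$ and a levelled forest with
all heights less than $2^J$, and put
\[
  \gamma=\frac1{10\sqrt J},\qquad \varepsilon=\frac1{200}.
\]
Fix probability measures $\mu,\nu$ on the leaves and a set $Z$ of leaves with
$\mu(Z)+\nu(Z)\le\varepsilon$. An \emph{exchange} is a pair $(\alpha,\beta)$
of probability measures on the leaves such that $\alpha+\beta=\mu+\nu$ and
$\alpha(z)=\mu(z)$ for all $z\in Z$. The exchanges form a compact set that
contains $(\mu,\nu)$. Let $(\alpha,\beta)$ be an exchange that maximizes
\begin{equation}\label{eq:objective}
  \Ent(\alpha)+\Ent(\beta)-\gamma\|\alpha-\mu\|.
\end{equation}
Our goal is to show that $\alpha$ and $\beta$ have a large overlap.

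We delete all nodes $x$ with $\mu(x)+\nu(x)=0$, which keeps the forest
levelled. A remaining leaf is \emph{free} if it is not in $Z$, and a node is
\emph{live} if its subtree contains a free leaf. Let $\alpha'$ and $\beta'$ be
the restrictions of $\alpha$ and $\beta$ to the free leaves, without
renormalization. We begin with the first-order condition for optimality.

\begin{lemma}\label{lem:first}
Every live node $x$ has $\alpha'(x)>0$ and $\beta'(x)>0$. Moreover, all
probability measures $p,q$ on the free leaves satisfy
\begin{equation}\label{eq:first}
  \sum_{x\text{ live}}\bigl(p(x)-q(x)\bigr)\ln\frac{\alpha(x)}{\beta(x)}
  \le\gamma\|p-q\|.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\alpha(z)=0$ for a free leaf $z$, so that $\beta(z)>0$. Since
$\alpha(Z)<1$, some free leaf $z'$ has $\alpha(z')>0$. Move a small mass
$\delta$ from $z'$ to $z$ in $\alpha$, and from $z$ to $z'$ in $\beta$. The
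result is an exchange. The term of $z$ in $\Ent(\alpha)$ grows by
$\delta\ln(1/\delta)$. Every other term of \eqref{eq:objective} either changes
by $O(\delta)$ or is an entropy term that starts at argument zero and does not
decrease. For small $\delta$ this contradicts maximality. The case
$\beta(z)=0$ is symmetric, and the first claim follows.

Consequently $(\alpha-\delta(p-q),\,\beta+\delta(p-q))$ is an exchange for all
small $\delta>0$. The derivative of its total entropy at $\delta=0$ is the
left side of \eqref{eq:first}. The penalty in \eqref{eq:objective} grows by at
most $\delta\gamma\|p-q\|$. Maximality gives \eqref{eq:first}.
\end{proof}

Next we show that $\alpha'$ and $\beta'$ nearly agree on the roots. The
argument does not need the trees to have similar depths.

\begin{lemma}\label{lem:roots}
$\sum_{y\text{ root}}\min\{\alpha'(y),\beta'(y)\}\ge0.88$.
\end{lemma}

\begin{proof}
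Suppose there are roots $y_1,y_2$ with $\alpha'(y_1)>e^\gamma\beta(y_1)$ and
$\beta'(y_2)>e^\gamma\alpha(y_2)$. They are live and distinct. Let $p$ be
$\alpha'$ conditioned on the tree of $y_1$, and let $q$ be $\beta'$
conditioned on the tree of $y_2$. The live nodes of any one height in the tree
of $y_1$ contribute exactly $\gamma$ to the right side of \eqref{eq:first}. By
$\alpha\ge\alpha'$ and Lemma~\ref{lem:facts}(d), they contribute at least
\[
  \sum_x\frac{\alpha'(x)}{\alpha'(y_1)}\ln\frac{\alpha'(x)}{\beta(x)}
  \ge\ln\frac{\alpha'(y_1)}{\beta(y_1)}>\gamma
\]
to the left side. The same holds for each height in the tree of $y_2$, and
other trees contribute nothing. This contradicts \eqref{eq:first}.

Hence either $\alpha'(y)\le e^\gamma\beta(y)$ for all roots, or
$\beta'(y)\le e^\gamma\alpha(y)$ for all roots. In the first case,
\[
  \min\{\alpha'(y),\beta'(y)\}\ge\alpha'(y)-\bigl(e^\gamma\beta(y)-\beta'(y)\bigr).
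\]
Summing over the roots gives at least $2-\varepsilon-e^{0.1}>0.88$. The second
case is symmetric.
\end{proof}

We now look inside the trees. Let $y$ be a live node and let $0\le g<h(y)$. On
the descendants $x$ of $y$ of height $g$, define the probability vectors
\[
  p_g(x)=\frac{\alpha'(x)}{\alpha'(y)},\quad
  q_g(x)=\frac{\beta'(x)}{\beta'(y)},\quad
  P_g(x)=\frac{\alpha(x)}{\alpha(y)},\quad
  Q_g(x)=\frac{\beta(x)}{\beta(y)},
\]
and put
\[
  H_y(g)=\hel(p_g,q_g),\qquad E_y(g)=D(p_g\|P_g)+D(q_g\|Q_g).
\]
Thus $H_y(g)$ measures how much the two sides disagree below $y$, while
$E_y(g)$ measures the distortion caused by $Z$.

\begin{lemma}\label{lem:inside}
Every live node $y$ satisfies
\[
  \sum_{g<h(y)}H_y(g)\le4\sum_{g<h(y)}E_y(g)+4\gamma^2h(y).
\]
\end{lemma}

\begin{proof}
We may assume $h(y)\ge1$. Apply \eqref{eq:first} with $p=p_0$ and $q=q_0$.
Only proper descendants of $y$ contribute. Fix a height $g<h(y)$. Since
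$p_g-q_g$ sums to zero, we may replace $\ln(\alpha/\beta)$ by $\ln(P_g/Q_g)$.
The contribution of height $g$ to the left side is therefore
\[
  D(p_g\|Q_g)+D(q_g\|P_g)-E_y(g).
\]
Averaging Lemma~\ref{lem:facts}(a) over $w=P_g$ and $w=Q_g$ gives
\[
  H_y(g)\le D(p_g\|Q_g)+D(q_g\|P_g)+E_y(g).
\]
So this contribution is at least $H_y(g)-2E_y(g)$. By
Lemma~\ref{lem:facts}(b), the contribution of height $g$ to the right side is
at most $2\gamma\sqrt{H_y(g)}\le H_y(g)/2+2\gamma^2$. Summing over $g$ and
rearranging proves the lemma.
\end{proof}

We measure the overlap of two masses $a,b$ by $ab/(a+b)$. The reason is that
refining a node lowers this quantity only by the \emph{square} of the
Hellinger distance.

\begin{lemma}\label{lem:harmonic}
For $a,b>0$ and positive probability vectors $p,q$,
\[
  \frac{ab}{a+b}-\sum_i\frac{ap_i\cdot bq_i}{ap_i+bq_i}
  \le\frac{ab}{a+b}\,\hel(p,q).
\]
\end{lemma}

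\begin{proof}
Let $\sigma_i=ap_i+bq_i$, $\theta_i=ap_i/\sigma_i$ and $\theta=a/(a+b)$. Then
$\theta$ is the $\sigma$-weighted mean of the $\theta_i$, so the left side is
\[
  \sum_i\sigma_i\bigl(\theta(1-\theta)-\theta_i(1-\theta_i)\bigr)
  =\sum_i\sigma_i(\theta_i-\theta)^2
  =\Bigl(\frac{ab}{a+b}\Bigr)^2\sum_i\frac{(p_i-q_i)^2}{\sigma_i}.
\]
By Cauchy--Schwarz, $(\sqrt{p_i}+\sqrt{q_i})^2\le\sigma_i(a+b)/(ab)$, and the
claim follows.
\end{proof}

We can now pass from the roots to the leaves by halving the height $J$ times.

\begin{lemma}[Exchange]\label{lem:exchange}
The exchange $(\alpha,\beta)$ satisfies
\begin{enumerate}
\item[(i)] $\Ent(\alpha)+\Ent(\beta)-\Ent(\mu)-\Ent(\nu)\ge\gamma\|\alpha-\mu\|$, and
\item[(ii)] $\sum_{z\text{ leaf}}\min\{\alpha(z),\beta(z)\}\ge1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $(\mu,\nu)$ is an exchange. For (ii), let $\Pi_g$
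consist of the live nodes of height $g$ and the live roots of height less than
$g$. The subtrees of the nodes in $\Pi_g$ partition the free leaves. Define
\begin{gather*}
  \omega(x)=\frac{\alpha'(x)\beta'(x)}{\alpha'(x)+\beta'(x)},\qquad
  R(g)=\sum_{x\in\Pi_g}\omega(x),\\
  K(g)=\sum_{x\in\Pi_g}\Bigl(\alpha'(x)\ln\frac{\alpha(x)}{\alpha'(x)}
       +\beta'(x)\ln\frac{\beta(x)}{\beta'(x)}\Bigr).
\end{gather*}
The number $\omega(x)$ lies between $\frac12\min\{\alpha'(x),\beta'(x)\}$ and
$\min\{\alpha'(x),\beta'(x)\}$. So it suffices to prove $R(0)\ge1/4$.

From $\ln z\le z-1$ we get $0\le K(g)\le\alpha(Z)+\beta(Z)\le\varepsilon$. For
$g<g'$, expanding the definitions gives
\begin{equation}\label{eq:chain}
\begin{split}
  K(g')-K(g)
  &=\sum_{y\in\Pi_{g'},\ h(y)>g}
    \bigl(\alpha'(y)D(p_g\|P_g)+\beta'(y)D(q_g\|Q_g)\bigr)\\
  &\ge\sum_{y\in\Pi_{g'},\ h(y)>g}\omega(y)E_y(g),
\end{split}
\end{equation}
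where the vectors in each summand are those of $y$. In particular, the numbers
$\kappa_i=K(i)-K(i-1)$ are nonnegative and have sum at most $\varepsilon$.

Put $g_j=2^j-1$. Fix $j\in[J]$, and let $Y$ be the set of nodes in $\Pi_{g_j}$
of height greater than $g_{j-1}$. We obtain $\Pi_{g_{j-1}}$ from $\Pi_{g_j}$
by replacing each $y\in Y$ by its live descendants of height $g_{j-1}$. By
Lemma~\ref{lem:harmonic},
\[
  R(g_j)-R(g_{j-1})\le\sum_{y\in Y}\omega(y)H_y(g_{j-1}).
\]
By Lemma~\ref{lem:facts}(c), $H_y(g_{j-1})\le H_y(g)$ for each of the
$2^{j-1}$ heights $g\le g_{j-1}$. As $h(y)<2^j$, Lemma~\ref{lem:inside} yields
\[
  H_y(g_{j-1})\le2^{3-j}\sum_{g<h(y)}E_y(g)+8\gamma^2 .
\]
Using \eqref{eq:chain} and $\sum_{y\in Y}\omega(y)\le1$, we obtain
\[
  R(g_j)-R(g_{j-1})
  \le2^{3-j}\sum_{g<g_j}\bigl(K(g_j)-K(g)\bigr)+8\gamma^2
  =2^{3-j}\sum_{1\le i<2^j}i\,\kappa_i+8\gamma^2 .
\]
Now sum over $j\in[J]$. Since $\sum_{j:\,2^j>i}2^{-j}\le2/i$, this gives
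\[
  R(g_J)-R(0)\le16\varepsilon+8\gamma^2J=0.16 .
\]
The set $\Pi_{g_J}$ consists of the live roots, so $R(g_J)\ge0.44$ by
Lemma~\ref{lem:roots}. Hence $R(0)\ge0.28$.
\end{proof}

\section{Lower Bounds for AWP and IPP}\label{sec:lower}

Fix an edge-ordered graph and an $s$-bounded blocking rule $\B$, and let
$\ell$ be the length of a longest admissible walk. We first describe the
population of agents. We then bound the numbers of accepted and of rejected
edges in terms of $\ell$.

An agent records every exchange at which it is present, whether or not it
moves. Formally, a \emph{history} of \emph{age} $k\ge0$ is a sequence
\[
  z=\bigl(v_0,(t_1,v_1),\dots,(t_k,v_k)\bigr)
\]
with $t_1<\dots<t_k$ in which $v_{i-1}$ and $v_i$ are endpoints of $e_{t_i}$,
possibly equal. It \emph{ends at} $v_k$. Removing consecutive repetitions from
$v_0,\dots,v_k$ gives an increasing walk $Q(z)$.

Consider the forest whose nodes are the pairs $(k,x)$, where $x$ is a history
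that is a prefix of some history of age $k$. If $x$ has age $0$, then $(k,x)$
is a root. Otherwise its parent is obtained by deleting the last entry of $x$.
We identify a history $z$ of age $k$ with the leaf $(k,z)$. Because the age is
part of every node, the forest is levelled. Its heights are at most $M<n^2$,
so Section~\ref{sec:util} applies with $J=\lceil2\log_2n\rceil$.

For every vertex $u$ we maintain a probability measure $\mu_u$ on the
histories that end at $u$. Initially $\mu_u$ is concentrated on $(u)$. For
$t=1,\dots,M$, we process the edge $e_t=uv$ as follows.
\begin{enumerate}
\item A history $z$ that ends at $u$ is \emph{blocked} if
$(u,v)\in\B(Q(x))$ for some prefix $x$ of $z$. For histories that end at $v$,
use the pair $(v,u)$. Let $Z$ be the set of blocked histories.
\item If $\mu_u(Z)+\mu_v(Z)>\varepsilon$, the edge is \emph{rejected} and
nothing changes.
\item Otherwise the edge is \emph{accepted}. Let $(\alpha,\beta)$ be the
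exchange of Lemma~\ref{lem:exchange} for $\mu_u$, $\mu_v$ and $Z$. The
\emph{cost} of the edge is $\|\alpha-\mu_u\|=\|\beta-\mu_v\|$. The new $\mu_u$
gives mass $\alpha(z)$ to the history $z$ extended by $(t,u)$. The new $\mu_v$
gives mass $\beta(z)$ to $z$ extended by $(t,v)$.
\end{enumerate}
Let $A$ be the number of accepted edges and $C$ their total cost. Every
accepted edge lengthens the walks of a constant mass of agents, which bounds
$A$.

\begin{lemma}\label{lem:progress}
$A\le4n\ell$.
\end{lemma}

\begin{proof}
Consider an accepted edge $e_t=uv$. The measures $\mu_u$ and $\mu_v$ have
disjoint supports. A blocked history $z$ that ends at $u$ has
$\beta(z)=\mu_v(z)=0$, so none of its mass crosses the edge. The same holds at
$v$. Every prefix of $Q(z)$ equals $Q(x)$ for some prefix $x$ of $z$. Hence,
by induction on $t$, all histories of positive mass have admissible walks.

For a history $z$, the mass that crosses the edge is $\beta(z)$ if $z$ ends at
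$u$, and $\alpha(z)$ if $z$ ends at $v$. By Lemma~\ref{lem:exchange}(ii), a
total mass of at least $1/4$ crosses. So the mass-weighted total length of all
walks grows by at least $1/4$. The total mass is $n$, so this length never
exceeds $n\ell$.
\end{proof}

The next lemma is loosely analogous to the averaging over automorphisms. It says
that the costs are paid for by spreading the agents with a common prefix, and
that they cannot be spread indefinitely. For a history $x$, let
\[
  m_u(x)=\sum_k\mu_u(k,x),\qquad W(x)=\sum_um_u(x).
\]
These are the masses of the histories with prefix $x$ at the vertex $u$ and in
the whole graph.

\begin{lemma}\label{lem:movement}
$\gamma C\le3(n+2A)\ln n$.
\end{lemma}

\begin{proof}
Consider the potential
\[
  \Psi=\sum_u\Ent(\mu_u)+\sum_xW(x)\ln W(x)
      =\sum_x\sum_{u,k}\mu_u(k,x)\ln\frac{W(x)}{\mu_u(k,x)} .
\]
Initially $\Psi=0$ and $\sum_xW(x)=n$.

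Let $e_t=uv$ be accepted. Since $\alpha+\beta=\mu_u+\mu_v$, the value $W(x)$
changes only if the last entry of $x$ has time $t$. Call these histories
\emph{new}. Their values rise from $0$ to the numbers $\alpha(z)$ and
$\beta(z)$, so $\sum_xW(x)$ grows by $2$. The new $\mu_u$ gives mass
$\alpha(k,x)$ to the inner node $(k+1,x)$, and its leaf masses are the numbers
$\alpha(z)$. Its value of $\Ent$ is therefore
\[
  \Ent(\alpha)+\sum_z\alpha(z)\ln\frac1{\alpha(z)},
\]
and similarly for $v$. The leaf terms cancel against the terms $W(x)\ln W(x)$
of the new histories. Thus $\Psi$ grows by exactly
$\Ent(\alpha)+\Ent(\beta)-\Ent(\mu_u)-\Ent(\mu_v)$, where $\mu_u,\mu_v$ are
the measures before the update. By Lemma~\ref{lem:exchange}(i), we have
$\Psi\ge\gamma C$ at the end.

For fixed $x$, the inner sum in the second expression for $\Psi$ is $W(x)$
times the Shannon entropy of a distribution on the pairs $(u,k)$. There are at
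most $n(M+1)\le n^3$ such pairs. So at the end
$\Psi\le3\ln n\sum_xW(x)=3(n+2A)\ln n$.
\end{proof}

It remains to charge the rejected edges to the costs. This is the only place
where we use that $\B$ is $s$-bounded.

\begin{lemma}\label{lem:reject}
$\varepsilon(M-A)\le s(n+2A+2C)$.
\end{lemma}

\begin{proof}
Let $m_u^*(x)$ be the largest value of $m_u(x)$ during the process. When the
edge $uv$ is processed, the blocked mass at $u$ is at most the sum of
$m_u^*(x)$ over all $x$ with $(u,v)\in\B(Q(x))$. For fixed $u$ and $x$, at
most $s$ vertices $v$ have this property, and each edge is processed once.
Every rejected edge has blocked mass greater than $\varepsilon$ at its two
endpoints together. Hence
\[
  \varepsilon(M-A)\le s\sum_{u,x}m_u^*(x).
\]
The number $m_u^*(x)$ is at most the initial value of $m_u(x)$ plus the sum of
all its increases. The initial values add up to $n$. At each endpoint of an
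accepted edge, the increases add up to $1$ over the new histories, and to at
most the cost of the edge over all other histories. So
$\sum_{u,x}m_u^*(x)\le n+2A+2C$.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every
edge-ordered graph with $n\ge2$ vertices and average degree $d$, and every
$s$-bounded blocking rule, there is an admissible walk of length at least
\[
  \frac{c\,d}{s\ln^{3/2}n}-1 .
\]
\end{theorem}

\begin{proof}
Lemmas~\ref{lem:movement} and~\ref{lem:reject} give
$M\le A+200s(n+2A)(1+60\sqrt J\ln n)$. Dividing by $n$ and using
Lemma~\ref{lem:progress}, we obtain
\[
  \frac d2\le4\ell+200s(1+8\ell)\bigl(1+60\sqrt J\ln n\bigr)
  =O\bigl(s(\ell+1)\ln^{3/2}n\bigr).\qedhere
\]
\end{proof}

Our bound for the problem of Chv\'atal and Koml\'os is a special case.

\begin{corollary}\label{cor:paths}
Every edge-ordered graph with $n\ge2$ vertices and average degree $d$ has an
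increasing path of length $\Omega(d/\log^{3/2}n)$. In particular,
$f(K_n)=\Omega(n/\log^{3/2}n)$. If a proper edge-colouring is given, the path
can be chosen so that its edges have distinct colours.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to the path rule. If $d>0$, a single edge is an
admissible walk, so the term $-1$ is absorbed by halving $c$. For the last
statement, also put into $\B(Q)$ both orientations of every edge that has the
colour of the last edge of $Q$, if $Q$ has an edge. The colouring is proper,
so this rule is $2$-bounded.
\end{proof}

\section{Upper Bound for AWP}\label{sec:upper}

We now show that the exponent in Theorem~\ref{thm:main} cannot be lowered. Let
$K_{N,N}$ have vertices $a_1,\dots,a_N$ and $b_1,\dots,b_N$, and order the
edges $a_xb_y$ lexicographically by $(x,y)$. For an increasing walk, list its
steps from an $a$-vertex to a $b$-vertex as
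$(a_{x_0},b_{y_0}),(a_{x_1},b_{y_1}),\dots$. Then $x_0<x_1<\cdots$ and
$y_0<y_1<\cdots$. We call any such sequence of points $(x_k,y_k)\in[N]^2$ a
\emph{chain}.

Consider a chain with indices $0,\dots,L$, where $L=2^m$, and put $r=N/L$. A
\emph{dyadic interval} is an interval $I=[j2^g,(j+1)2^g]\subseteq[0,L]$ with
integers $j,g\ge0$. Its length is $|I|=2^g$. Let $X_I$ and $Y_I$ be the
increments of $x$ and $y$ between the endpoints of $I$. If $I$ has left
endpoint $k_0$, we call $I$ \emph{$\theta$-straight} if all integers $k\in I$
satisfy
\[
  \Bigl|\frac{x_k-x_{k_0}}{X_I}-\frac{k-k_0}{|I|}\Bigr|\le\theta
  \qquad\text{and}\qquad
  \Bigl|\frac{y_k-y_{k_0}}{Y_I}-\frac{k-k_0}{|I|}\Bigr|\le\theta .
\]
All dyadic intervals together have length $(m+1)L$. By the next lemma, most of
this length comes from straight intervals once $\theta$ is a large multiple of
$\sqrt{(\ln r)/m}$.

\begin{lemma}\label{lem:straight}
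For every $\theta>0$, the dyadic intervals that are not $\theta$-straight have
total length at most $10^4L(\ln r)/\theta^2$.
\end{lemma}

\begin{proof}
We treat the coordinate $x$. For $|I|\ge2$, write the increments on the two
halves of $I$ as $(1\pm\delta_I)X_I/2$ with $0\le\delta_I<1$. Let
$F_g=\sum_{|I|=2^g}|I|\ln(X_I/|I|)$. Then $F_0\ge0$, $F_m\le L\ln r$, and
\[
  F_g-F_{g-1}=-\frac12\sum_{|I|=2^g}|I|\ln(1-\delta_I^2)
  \ge\frac12\sum_{|I|=2^g}|I|\,\delta_I^2 .
\]
Therefore $\sum_I|I|\delta_I^2\le2L\ln r$.

Put $\eta=\theta/13$. Call $I$ \emph{rough} if, for some $i\ge0$, a dyadic
interval $I'\subseteq I$ of length $2^{-i}|I|\ge2$ has
$\delta_{I'}>1.5^i\eta$. In that case
$|I|\le(8/9)^i|I'|\delta_{I'}^2/\eta^2$. The pair $(I',i)$ determines $I$, so
the rough intervals have total length at most $18L(\ln r)/\eta^2$.

Suppose that $I$ is not rough, and let $i_0\ge0$ be the least integer with
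$1.5^{i_0}\eta>0.1$. For $i\le i_0$, every dyadic subinterval of length
$2^{-i}|I|$ has increment at most $0.55^iX_I$. Let $\phi_i$ interpolate
$k\mapsto x_k$ linearly between the endpoints of the dyadic subintervals of
$I$ of length $\max\{2^{-i}|I|,1\}$. For $i<i_0$ we have
\[
  |\phi_{i+1}-\phi_i|\le\tfrac12\,\eta\,(1.5\cdot0.55)^iX_I ,
\]
and these bounds add up to less than $3\eta X_I$. By monotonicity,
\[
  |x_k-\phi_{i_0}(k)|\le0.55^{i_0}X_I\le1.5^{-i_0}X_I<10\eta X_I .
\]
Hence $|x_k-\phi_0(k)|\le\theta X_I$, which is the required inequality for
$x$. The same argument applies to $y$, and $2\cdot18\cdot13^2<10^4$.
\end{proof}

On a straight interval, the next part of a walk can be predicted from the
previous part. The adversary makes such a prediction for every vertex $a_x$,
at the scale given by the distance from the current position to $x$.

\begin{theorem}\label{thm:upper}
For all sufficiently large $N$, the lexicographically ordered $K_{N,N}$ has a
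$1$-bounded blocking rule under which every admissible walk has length
$O\bigl(N(\log\log N/\log N)^{3/2}\bigr)$.
\end{theorem}

\begin{proof}
Let $c_1>0$ be a small constant, fixed below, and let
$r_0=c_1(\ln N/\ln\ln N)^{3/2}$. Choose $L=2^m$ such that
$r=N/L\in[r_0,2r_0)$, and put $\theta=300\sqrt{(\ln r)/m}$. For large $N$ we
have
\[
  r\ge3,\quad m\ge\ln N,\quad \ln r\le2\ln\ln N,\quad
  \theta\le\tfrac1{240},\quad \sqrt L\ge\max\{8,1/\theta\}.
\]

We choose the rule at random. For every chain $(x_0,y_0),\dots,(x_k,y_k)$ and
every $x\in[N]$ with $x>x_k$, we make the following choice independently. Let
$j<k$ be the largest index with $x_k-x_j\ge x-x_k$, and put
\[
  \hat y=y_k+\frac{x-x_k}{x_k-x_j}\,(y_k-y_j).
\]
Choose $y$ uniformly among the elements of $[N]$ within distance
$80\theta(y_k-y_j)$ of $\hat y$, and say that the chain \emph{forbids}
$(a_x,b_y)$. If there is no such $j$ or no such $y$, it forbids nothing at
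$a_x$. If the last step of a walk $Q$ enters a $b$-vertex, let $\B(Q)$ be the
set of pairs that its chain forbids. Otherwise let $\B(Q)=\emptyset$. This
rule is $1$-bounded.

Fix a chain with indices $0,\dots,L$. For $k<k'$, let $\mathcal E_{k,k'}$ be
the event that its prefix up to index $k$ forbids $(a_{x_{k'}},b_{y_{k'}})$.
These events depend on different random choices, so they are independent. The
chain \emph{survives} if none of them occurs.

Call a dyadic interval $I$ \emph{useful} if it is $\theta$-straight,
$|I|\ge\sqrt L$ and $Y_I\le4r|I|$. At least $m/2$ dyadic lengths are at least
$\sqrt L$. For each of them, the intervals with $Y_I>4r|I|$ have total length
at most $N/(4r)=L/4$. By Lemma~\ref{lem:straight}, the useful intervals have
total length at least $3mL/8-mL/9\ge mL/4$.

Let $I$ be useful, with left endpoint $k_0$. For $i\in I$ put
\[
  \xi_i=\frac{x_i-x_{k_0}}{X_I},\qquad
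  \zeta_i=\frac{y_i-y_{k_0}}{Y_I}-\xi_i ,
\]
so that $|\zeta_i|\le2\theta$. Consider indices $k,k'$ with
$(k-k_0)/|I|\in[\frac58,\frac68)$ and $(k'-k_0)/|I|\in[\frac78,1)$. Then
\[
  \tfrac18-2\theta\le\xi_{k'}-\xi_k\le\tfrac38+2\theta<\tfrac58-\theta\le\xi_k .
\]
So for the prefix up to $k$ and for $x=x_{k'}$, the index $j$ exists and lies
in $I$. Moreover,
\[
  \frac{y_k-y_j}{Y_I}\ge\xi_k-\xi_j-4\theta\ge\tfrac18-6\theta\ge\tfrac1{10}.
\]
With $\lambda=(\xi_{k'}-\xi_k)/(\xi_k-\xi_j)\in(0,1]$, we get
\[
  |\hat y-y_{k'}|=Y_I\,\bigl|\zeta_k+\lambda(\zeta_k-\zeta_j)-\zeta_{k'}\bigr|
  \le8\theta Y_I\le80\theta(y_k-y_j).
\]
Thus $y_{k'}$ is one of the candidates for $y$, and
\[
  \Pr[\mathcal E_{k,k'}]\ge\frac1{160\theta Y_I+1}\ge\frac1{641\,\theta r|I|}.
\]

There are $|I|^2/64$ such pairs $(k,k')$ for $I$. Different intervals give
different pairs, because the right half of $I$ is the smallest half-open
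dyadic interval that contains both $k$ and $k'$. So the chain survives with
probability at most
\[
  \exp\Bigl(-\frac{mL}{4\cdot64\cdot641\,\theta r}\Bigr)
  =\exp\Bigl(-\frac{c_0Lm^{3/2}}{r\sqrt{\ln r}}\Bigr),
\]
where $c_0>0$ is an absolute constant. The number of chains with $L+1$ points
is
\[
  \binom N{L+1}^2\le(er)^{2(L+1)}\le\exp(8L\ln r).
\]
We have $r\ln^{3/2}r\le6c_1m^{3/2}$. For $c_1=c_0/50$, the expected number of
surviving chains is therefore less than one. Fix a rule for which no chain
survives. Then an admissible walk makes at most $L$ steps from an $a$-vertex
to a $b$-vertex, so its length is at most $2L+1=O(N/r_0)$.
\end{proof}

\section{Conclusions \& Future Work}

We have shown that every edge-ordering of $K_n$ has an increasing path of
length $\Omega(n/\log^{3/2}n)$. This answers the question of Chv\'atal and
Koml\'os up to a polylogarithmic factor. The same bound holds against every
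$1$-bounded blocking rule, and there it is tight up to a factor
$O((\log\log n)^{3/2})$.

The exact order of $f(K_n)$ is not determined by our results. The rule in
Theorem~\ref{thm:upper} uses the direction in which the walk has been
travelling, whereas the path rule depends only on the last vertex. A smaller
exponent for \ipp{} would have to exploit a difference of this kind. Two
further questions are whether $\log n$ can be replaced by $\log d$ in the
bound for \ipp, and whether a path of the guaranteed length can be found in
polynomial time. Our measures may have exponentially large support, so the
proof does not directly give such an algorithm.

\end{document}
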